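\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\title{Sobolev extension domains of higher order are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\R}^n}
\newcommand{\Zn}{\mathbb{Z}^n}
\newcommand{\ed}{{(\epsilon,\delta)}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Wkp}{W^{k,p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{known}{Theorem}
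\renewcommand{\theknown}{\Alph{known}}

\begin{document}

\begin{abstract}
We prove that for $n,k\geq 2$, the problem of characterizing the $W^{k,p}$-extension domains in $\Rn$ contains the problem of characterizing the operators $L$ of order $k$, with bounded measurable coefficients, which satisfy $\|\nabla^k f\|_p\leq C\|Lf\|_p$. To each $L$ we associate a bounded domain which is a $W^{k,p}$-extension domain for exactly those $p\in[1,\infty)$ for which this estimate holds. All these domains are arbitrarily small bi-Lipschitz perturbations of a single one. As an application, the set of exponents in $(1,\infty)$ for which a domain has the extension property can be any open set if $n\geq 3$, and any open set containing $2$ if $n=2$.
\end{abstract}
\maketitle

\section{Introduction}
A domain $\Omega\subset\Rn$ is a {\em $\Wkp$-extension domain} if every function in the Sobolev space $\Wkp(\Omega)$ is the restriction of a function in $\Wkp(\Rn)$. Can this property be read off from the shape of $\Omega$?

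For several spaces of low smoothness it can. Jones \cite{jones1} found the extension domains for BMO, which by \cite{GO} are the uniform domains. Butaev and Dafni \cite{BD} showed that those for the nonhomogeneous space bmo are the $\ed$-domains. For $W^{s,p}$ with $0<s<1$, Zhou \cite{zhou} proved that the answer is a measure density condition. As noted in \cite{BD}, the question has remained open for Sobolev spaces in general. Finding a geometric characterization for given $k$ and $p$ is Problem 1.2 of Shvartsman and Zobin \cite{SZ}, who state it for the homogeneous norm.

The $\ed$ condition is sufficient for all $k$ and $p$, and it is necessary for finitely connected planar domains when $k=1$ and $p=2$ \cite{jones2}. Among bounded simply connected planar domains, conditions on curves also characterize the extension property for $k=1$, $1<p<2$ \cite{KRZ}, and for all $k$ when $p>2$ \cite{SZ}. For arbitrary domains there are criteria which compare $\Wkp(\Omega)$ with other function spaces \cite{HKT,MM}. When $k=1$, two general facts support the hope for a geometric answer: the extension property is bi-Lipschitz invariant for $p>1$ \cite{HKT}, and it passes from an exponent $p>n$ to larger exponents \cite{koskela}. A warning about higher orders comes from Zobin \cite{zobin}, whose work is the closest to ours. For each $k\geq2$ he constructed an infinitely connected planar $W^{k,\infty}$-extension domain which is not quasiconvex.

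We show that for $k\geq2$ the extension problem contains a basic problem about linear differential operators. Let $\nabla^kf$ be the symmetric tensor of derivatives of order $k$ of a real-valued function $f$, and let
\begin{equation}\label{def-L}
Lf(x)=A(x)\nabla^kf(x).
\end{equation}
Here $A$ is a bounded measurable function on $\Rn$ whose values are linear maps from symmetric $k$-tensors to some Euclidean space. No ellipticity is assumed. Consider the a priori estimate
\begin{equation}\label{CZ}
\|\nabla^kf\|_{L^p(\Rn)}\leq C\|Lf\|_{L^p(\Rn)}\qquad\text{for all } f\in C_c^\infty(\Rn).
\end{equation}
For the Laplacian this is the Calder\'on-Zygmund inequality, which holds for $1<p<\infty$ and fails for $p=1$ \cite{ornstein}. In general it depends delicately on $A$ and $p$. For instance, for each $p\in(1,\infty)\setminus\{2\}$ it fails for some uniformly elliptic operator in the plane with piecewise constant coefficients \cite{DK}.

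Our main result is the following.

\begin{theorem}\label{thm-main}
Let $n\geq2$ and $k\geq2$. There is a bounded domain $\Omega_0\subset\Rn$, whose boundary is locally Lipschitz except at one point, with the following property. For every operator $L$ of the form \eqref{def-L} and every $\epsilon>0$ there is a $(1+\epsilon)$-bi-Lipschitz homeomorphism $\Phi$ of $\Rn$ such that, for $\Omega=\Phi(\Omega_0)$ and each $1\leq p<\infty$, the following are equivalent:
\begin{itemize}
\item $\Omega$ is a $\Wkp$-extension domain;
\item there is a bounded linear extension operator $\Wkp(\Omega)\to\Wkp(\Rn)$;
\item $L$ satisfies \eqref{CZ} with some constant $C$.
\end{itemize}
\end{theorem}

Thus any necessary and sufficient condition for extension, whatever its form, has to decide \eqref{CZ} for every $L$. It must do so by distinguishing between domains which are almost isometric. Conditions that control lengths of curves, distances to the boundary, measures or first-order capacities up to multiplicative constants cannot do this. In this sense the geometric characterization problem has a negative answer for all $n,k\geq2$ and all finite $p$. We make no claim about $p=\infty$, or about domains of restricted topology.

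Since one domain serves for all $p$, the theorem also shows how freely the extension property can depend on the exponent. This contrasts with the monotonicity results in \cite{koskela} and \cite[Theorem 1.6]{SZ}.

\begin{cor}\label{cor-exp}
Let $n,k\geq2$ and let $\cZ$ be a relatively closed subset of $(1,\infty)$, with $2\notin\cZ$ if $n=2$. There is a bounded domain in $\Rn$ which, for $1<p<\infty$, is a $\Wkp$-extension domain if and only if $p\notin\cZ$.
\end{cor}

The proof follows a mechanical picture. On a Lipschitz domain, a function with small derivatives of order $k$ is close to a polynomial of degree less than $k$. We regard the domain as a rigid body and the polynomial as its position. A {\em hinge} along a hyperplane $\{\ell=0\}$ lets the positions of two bodies differ by a multiple of $\ell^{k-1}$, and by nothing else. In Section~\ref{sec-linkages} we show that systems of ideal hinges can compute any linear function of the relative positions, even in the plane. The idea of assembling arbitrary relations from a few mechanical parts goes back to Kempe \cite{kempe}. In linear elasticity it appears in the work of Camar-Eddine and Seppecher \cite{CS} and of Milton and Seppecher \cite{MS}; the latter also remove crossings from planar networks.

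The main difficulty is to build a hinge without destroying the extension property. A thin neck will not do: for $p>n$, Morrey's inequality does not allow $\nabla^{k-1}u$ to jump across it. In Section~\ref{sec-hinges} we construct a self-similar hinge, made of many smaller hinges which are forced to turn together, and which works for all $p$ at once.

In Section~\ref{sec-domain} we discretize $L$ and define $\Omega_0$ and $\Phi$. The necessity of \eqref{CZ} is Theorem~\ref{thm-nec} in Section~\ref{sec-nec}, and its sufficiency is Theorem~\ref{thm-suff} in Section~\ref{sec-suff}. Corollary~\ref{cor-exp} is proved in Section~\ref{sec-exp}.

\section{Linkages}\label{sec-linkages}
From now on $n,k\geq2$ are fixed. We write $B_r$ for the open ball of radius $r$ about the origin and $\be_1,\dots,\be_n$ for the standard basis. The notation $a\lesssim b$ means $a\leq Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Let $\cP$ be the space of polynomials of degree at most $k-1$, let $d=\dim\cP$, and put $|P|=\|P\|_{L^2(B_1)}$.

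An open set $G$, not necessarily connected, is {\em Lipschitz with constants $r,M$} if in every ball of radius $r$ centered on $\partial G$ it agrees with a rotated copy of the region above the graph of an $M$-Lipschitz function.

\begin{known}[Stein {\cite[Chapter VI, \S3]{stein}}]\label{thm-stein}
If $G$ is Lipschitz with constants $r,M$ and $1\leq p\leq\infty$, there is a linear extension operator $\Wkp(G)\to\Wkp(\Rn)$ whose norm is bounded in terms of $n,k,p,r,M$.
\end{known}

For a bounded nonempty open set $G'$, let $\pi_{G'}$ be the orthogonal projection of $L^2(G')$ onto $\cP$, extended to $L^1(G')$. If $G\supset G'$ is a bounded Lipschitz domain, we have the Poincar\'e inequality
\begin{equation}\label{poincare}
\|u-\pi_{G'}u\|_{\Wkp(G)}\lesssim\|\nabla^ku\|_{L^p(G)}.
\end{equation}
It follows by iterating the first-order inequality, so the constant is uniform over $2$-bi-Lipschitz images of the pair $(G,G')$.

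\subsection{Motions and linear maps}
For an affine hyperplane $H$, let $\ell_H$ be an affine function vanishing on $H$ with $|\nabla\ell_H|=1$, and put $V_H=\R\,\ell_H^{k-1}$. We write $H_0=\{x_n=0\}$ and $V_0=V_{H_0}$.

\begin{definition}
A linkage is a connected graph, possibly with multiple edges, in which each edge $e$ has distinct endpoints $e^-,e^+$ and is labelled by a hyperplane $H_e$. A state assigns a polynomial $P_v\in\cP$ to each vertex $v$. Its jump and its defect at $e$ are
\[
P_e=P_{e^+}-P_{e^-},\qquad \delta_e=\dist(P_e,V_{H_e}).
\]
A motion is a state all of whose defects vanish.
\end{definition}

We call the labelled edges hinges. Two parallel hinges with different hyperplanes form a {\em weld}: in a motion, their endpoints carry the same polynomial. In a finite linkage, $\sum\delta_e$ is a norm on states modulo motions. Hence for each state $(P_v)$ there is a motion $(P_v')$ with
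\begin{equation}\label{near-motion}
\max_v|P_v-P'_v|\lesssim\sum_e\delta_e.
\end{equation}

A nonzero linear functional $f$ on $\cP$ cannot vanish on $V_H$ for all $H$ in a nonempty open set of hyperplanes. Indeed, $f(\ell^{k-1})$ is a polynomial in the coefficients of the affine function $\ell$, and the powers $\ell^{k-1}$ span $\cP$ by polarization. Fix a nonempty open set $\cH$ of hyperplanes. It follows that $\cP$ has a basis consisting of powers $\ell_H^{k-1}$ with $H\in\cH$. We call such a basis $(\varphi_i)$ {\em admissible} and denote the dual basis by $(\varphi_i^*)$.

\begin{lem}\label{lem-compute}
Let $a\geq2$ and let $T:\cP^a\to\cP^a$ be a linear map which vanishes on constant tuples. There is a finite linkage $\cL(T)$ with hyperplanes in $\cH$, having $a$ input vertices and $a$ output vertices, with the following property. Each assignment $\bP=(P_1,\dots,P_a)$ to the inputs extends to exactly one motion, and its values at the outputs are $P_1+(T\bP)_b$, $1\leq b\leq a$.

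For $T$ near $0$ the graph can be taken independent of $T$, with hyperplanes which converge to those of $\cL(0)$ as $T\to0$.
\end{lem}

\begin{proof}
We start from the inputs and add vertices step by step, naming each vertex after the polynomial it carries. Let $(\psi_i)$ be an admissible basis. Join two existing vertices $P,Q$ by a new path of $d$ hinges, labelled by the hyperplanes of this basis, beginning with that of $\psi_i$. Every motion extends uniquely to the path, and the first new vertex carries
\begin{equation}\label{step}
P+\psi_i^*(Q-P)\psi_i.
\end{equation}

Fix an admissible basis $(\varphi_i)$ and indices $i\neq j$. If $H\in\cH$ and $\varphi_j^*(\ell_H^{k-1})\neq0$, we may replace $\varphi_j$ by $\ell_H^{k-1}$. In the new basis the functional dual to $\varphi_i$ is $\varphi_i^*+t\varphi_j^*$, where
\[
t=t(H)=-\varphi_i^*(\ell_H^{k-1})/\varphi_j^*(\ell_H^{k-1}).
\]
Given vertices $P,Q,R$, three steps of the form \eqref{step} produce
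\begin{gather*}
X=P+\varphi_j^*(Q-P)\varphi_j,\qquad Y=P+\varphi_j^*(R-P)\varphi_j,\\
Z=Y+(\varphi_i^*+t\varphi_j^*)(X-Y)\varphi_i=Y+t\varphi_j^*(Q-R)\varphi_i.
\end{gather*}
A fourth step produces $P+\varphi_i^*(Z-P)\varphi_i$, which equals
\begin{equation}\label{add}
P+s\,\varphi_j^*(Q-R)\varphi_i
\end{equation}
with $s=t(H)$.

The smooth function $t$ is not constant on any open set, so its differential is nonzero at some $H^*\in\cH$. Apply the construction with $H$, and then with $H^*$ and with $Q,R$ interchanged. This gives \eqref{add} with $s=t(H)-t(H^*)$. We thus obtain every small $s$ with a fixed graph, and with hyperplanes depending continuously on $s$. Repetition gives every real $s$. To get \eqref{add} with $j=i$, choose $l\neq i$, produce $Q'=R+\varphi_i^*(Q-R)\varphi_l$, and then produce $P+s\varphi_l^*(Q'-R)\varphi_i$.

Finally, $(T\bP)_b=\sum_{c,i,j}s_{bcij}\,\varphi_j^*(P_c-P_1)\varphi_i$, with coefficients depending linearly on $T$. We add these terms to $P_1$ one at a time. We include the terms with coefficient zero, so that the graph is connected and does not depend on small $T$.
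\end{proof}

\subsection{Removing crossings in the plane}\label{sec-cross}
For $n\geq3$ every finite graph can be drawn in $\Rn$ without crossings. In the plane we need one more device.

\begin{lem}\label{lem-cross}
There is a finite linkage with hyperplanes in $\cH$ which can be drawn without crossings in a closed disc, with four vertices $1,2,3,4$ in this order on the boundary, and which has the following property. Each pair $P_1,P_2\in\cP$ extends to exactly one motion, and in this motion $P_3=P_1$ and $P_4=P_2$.
\end{lem}

\begin{proof}
Choose an admissible basis $(\psi_j)$. The hyperplanes $H\in\cH$ with $\psi_j^*(\ell_H^{k-1})\neq0$ for all $j$ form a nonempty open set. Hence there is an admissible basis $(\varphi_i)$ with $\psi_j^*(\varphi_i)\neq0$ for all $i,j$. A path of $d-1$ hinges, labelled by all elements of this basis except $\varphi_i$, imposes the single condition that $\varphi_i^*$ has the same value at its two ends. Its interior vertices are then determined. The same applies to $\psi_j^*$.

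Take a square grid of vertices $Z_{ij}$, $1\leq i,j\leq d$, and put $Z_{i0}=P_1$, $Z_{0j}=P_2$, $Z_{i,d+1}=P_3$, $Z_{d+1,j}=P_4$. With $\varphi_{d+1}=\varphi_1$, impose
\begin{align*}
Z_{ij}-Z_{i,j-1}&\in\R\varphi_{i+1}, &&1\leq i,j\leq d,\\
\varphi_i^*(Z_{i,d+1}-Z_{id})&=0, &&1\leq i\leq d,\\
\psi_j^*(Z_{ij}-Z_{i-1,j})&=0, &&1\leq i\leq d+1,\ 1\leq j\leq d.
\end{align*}
The resulting graph is planar. Since $\psi_j^*(\varphi_{i+1})\neq0$, the grid values are determined successively by $P_1$ and $P_2$. The functional $\varphi_i^*$ is constant along row $i$, and $\psi_j^*$ is constant along column $j$. The remaining conditions therefore say exactly that $P_3=P_1$ and $P_4=P_2$.
\end{proof}

Suppose a graph is drawn in the plane with isolated transversal double points. To {\em uncross} it, we insert the linkage of Lemma~\ref{lem-cross} in a small disc about each double point. This cuts each edge $e$ into pieces. The last piece takes over the role of $e$, and the others are replaced by welds.

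Every state of the old graph has a unique extension for which the newly added hinges have zero defect, and in this extension the last piece of $e$ has the old jump $P_e$. In particular the motions are in one-to-one correspondence. By \eqref{near-motion}, in an arbitrary state the value at a new vertex differs from this extension by at most a constant times the sum of the defects of the new hinges along the one or two old edges concerned.

\subsection{Frames}\label{sec-frames}
We next thicken a graph into a family of bodies. Put
\[
\Sigma^\pm(a,b)=\{x:\pm x_n>|x|/2,\ a<|x|<b\},\qquad \Pi^\pm=\Sigma^\pm(1,2).
\]
A system of {\em sockets} consists of similarities $\sigma_e$, one for each edge, such that $\sigma_e(H_0)=H_e$ and the balls $\sigma_e(\overline{B_3})$ are disjoint. A {\em frame} consists of bounded Lipschitz domains $D_v$ with disjoint closures, one for each vertex, such that
\[
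D_{e^\pm}\cap\sigma_e(B_3)=\sigma_e(\Sigma^\pm(1,3))
\]
and no other $D_v$ meets $\sigma_e(B_3)$. We call the $D_v$ bodies.

If a finite graph is drawn by smooth arcs without crossings, every system of sockets has a frame. To see this, move the drawing by an isotopy so that each edge $e$ passes through its ball along the diameter from $\sigma_e(-3\be_n)$ to $\sigma_e(3\be_n)$, and nothing else meets the balls. The isotopy can be supported in any connected open set which contains the balls and an interior point of each edge. Deleting the parts inside the balls $\sigma_e(B_1)$ leaves disjoint trees, one for each vertex. Take thin tubular neighborhoods of these trees and widen their ends into the prescribed cones.

\section{Self-similar hinges}\label{sec-hinges}
For a function $u$ on $\Pi^+\cup\Pi^-$, put $Ju=\pi_{\Pi^+}u-\pi_{\Pi^-}u$. This section is devoted to the following result.

\begin{prop}\label{prop-hinge}
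There are Lipschitz domains $Y_N\subset B_2$, $N\geq0$, with $Y_N\setminus\overline{B_1}=\Pi^+\cup\Pi^-$, such that the following hold for each $1\leq p<\infty$, with constants independent of $N$.
\begin{itemize}
\item[(i)] Every $u\in\Wkp(Y_N)$ satisfies $\dist(Ju,V_0)\lesssim\|\nabla^ku\|_{L^p(Y_N)}$.
\item[(ii)] Every $u\in\Wkp(Y_N)$ has an extension $U\in\Wkp(B_2)$, depending linearly on $u$, with
\[
\|\nabla^kU\|_{L^p(B_2)}\lesssim\|\nabla^ku\|_{L^p(Y_N)}+|Ju|.
\]
\item[(iii)] There is $w_N\in W^{k,\infty}(Y_N)$ with $w_N=0$ on $\Pi^-$, $w_N=x_n^{k-1}$ on $\Pi^+$, and $|\nabla^kw_N|\lesssim2^{-N}$.
\end{itemize}
\end{prop}

\subsection{A hinge made of smaller hinges}
Placing hinges in series reduces the amount by which each must turn. Placing them in parallel reduces the effect of their defects. The next lemma shows that there is room to gain in both ways at once.

\begin{lem}\label{lem-cell}
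There are a number $\rho\in(0,1)$, a finite linkage with two distinguished vertices $v^\pm$, and sockets of ratio $\rho$ with $\sigma_e(\overline{B_3})\subset B_{1/2}$, such that the following hold. The graph can be drawn without crossings with $v^\pm$ at $\pm\be_n/2$ and the rest inside $B_{1/2}$. Moreover, writing
\[
J=P_{v^+}-P_{v^-},\qquad J_e=\rho^{-k}P_e\circ\sigma_e,
\]
we have:
\begin{itemize}
\item[(a)] each $J\in V_0$ is attained by a motion, and every motion satisfies $\max_e|J_e|\leq\frac12|J|$;
\item[(b)] every state satisfies $\dist(J,V_0)\leq\frac12\sum_e\rho^n\dist(J_e,V_0)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cH$ consist of the hyperplanes which meet $B_{1/4}$ and are not parallel to $\be_1$, and let
\[
\cR=\{(P,P',P'')\in\cP^3: P'-P=P''-P'\in V_0\}.
\]
Apply Lemma~\ref{lem-compute} to a map with kernel $\cR$, and weld each output to the first input. If $n=2$, draw the graph in a disc with the inputs on the boundary, and uncross it. We obtain a linkage $\cG$, with hyperplanes in $\cH$, whose motions correspond bijectively to the input triples in $\cR$. Constant triples give constant motions, so every motion satisfies
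\begin{equation}\label{G1}
|P_g|\lesssim|P'-P|\qquad\text{for each edge $g$ of $\cG$}.
\end{equation}
By \eqref{near-motion}, every state satisfies
\begin{equation}\label{G2}
\dist(P'-P,V_0)+\dist(P''-P',V_0)\lesssim\sum_g\delta_g.
\end{equation}

Let $y_1,\dots,y_n$ be affinely independent points of a hyperplane $H$. A polynomial $Q\in\cP$ lies in $V_H$ if and only if its derivatives of order at most $k-2$ vanish at these points. Indeed, take coordinates with $y_1=0$ and $H=H_0$. The vanishing at $y_1$ says that $Q$ is homogeneous of degree $k-1$. Its derivatives of order $k-2$ are linear and vanish on $H_0$, which leaves only multiples of $x_n^{k-1}$. The converse is clear.

For each $g$ choose $n$ affinely independent points in $H_g\cap B_{1/4}$, all the chosen points being distinct. Surround them by small closed $(n-1)$-dimensional discs $O_{g,1},\dots,O_{g,n}\subset H_g\cap B_{1/4}$. By compactness, if the discs are small enough,
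\begin{equation}\label{G3}
\dist(Q,V_{H_g})\lesssim\sum_{a=1}^n\max_{|\alpha|\leq k-2}|\partial^\alpha Q(y_a)|
\qquad\text{for all } Q\in\cP,\ y_a\in O_{g,a}.
\end{equation}
As $\be_1$ is transversal to each $H_g$, we may also arrange, for some $s_0\in(0,1/8)$, that the discs $O_{g,a}+s\be_1$ with $0\leq s\leq s_0$ are disjoint for distinct triples $(g,a,s)$. Translation by $s\be_1$ preserves $V_0$ and $\cR$. Hence \eqref{G1}--\eqref{G3} hold uniformly for the corresponding translates of $\cG$. In the rest of this proof, implicit constants depend only on the choices made so far.

\textit{The construction.} Let $\Lambda\geq2$ be a large number, fixed at the end, and put
\[
M=\lceil\Lambda/\rho\rceil,\qquad \mu=\lceil\Lambda\rho^{2-n}\rceil.
\]
Take vertices $0,1,\dots,M$, with $v^-=0$ and $v^+=M$. For $1\leq i\leq M-1$ attach a copy $\cG_i$ of $\cG$, translated by some $s_i\be_1$, with inputs $i-1,i,i+1$. Replace each edge $g$ of $\cG_i$ by $n\mu$ parallel edges with the same hyperplane. For each $a$, the sockets of $\mu$ of these edges will be centered in $O_{g,a}+s_i\be_1$. When $n=2$, we place the vertices $0,\dots,M$ on a line and draw the $\cG_i$ alternately above and below it. This gives a drawing without crossings in which $v^\pm$ lie on the outer face.

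We check that the sockets fit. Each disc contains at least $c\rho^{1-n}$ points at mutual distances at least $7\rho$, for some $c>0$. Choose $K\geq8\Lambda^2/c$ distinct values in $[0,s_0]$. Then choose $\rho<1/24$ so small that $M\geq K$ and the discs translated by these values are at mutual distances at least $7\rho$. Select the $s_i$ among these values, using each at most $2M/K$ times. The number of centers needed in one disc is at most
\[
2M\mu/K\leq8\Lambda^2\rho^{1-n}/K\leq c\rho^{1-n},
\]
as required.

\textit{Proof of} (a). The motions are given by the sequences with $P_i-P_{i-1}=J/M\in V_0$. By \eqref{G1}, each jump is $t_e\ell_{H_e}^{k-1}$ with $|t_e|\lesssim|J|/M$. Thus $J_e=\pm t_e\rho^{-1}x_n^{k-1}$, and
\[
|J_e|\lesssim|J|/(M\rho)\leq|J|/\Lambda.
\]

\textit{Proof of} (b). The elements of $V_0$ have vanishing derivatives of order at most $k-2$ at the origin. By scaling,
\[
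\max_{|\alpha|\leq k-2}|\partial^\alpha P_e(\sigma_e(0))|\lesssim\rho^2\dist(J_e,V_0).
\]
For each edge $g$ of $\cG_i$, divide its $n\mu$ centers into $\mu$ groups with one point in each disc, and average \eqref{G3} over the groups. Summing \eqref{G2} over $i$, we get
\[
\dist(J,V_0)\lesssim\frac{\rho^2}{\mu}\sum_e\dist(J_e,V_0)\leq\frac1\Lambda\sum_e\rho^n\dist(J_e,V_0).
\]
Both assertions follow when $\Lambda$ is large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-hinge}}
Fix the linkage and sockets of Lemma~\ref{lem-cell}. From now on constants may depend on them. As in Section~\ref{sec-frames}, choose a frame for which $D_{v^\pm}\setminus\overline{B_{1/2}}=\Sigma^\pm(1/2,2)$ and all other bodies lie in $B_{1/2}$. Put $D=\bigcup_vD_v$ and
\[
Y_0=B_1\cup\Sigma^+(0,2)\cup\Sigma^-(0,2),\qquad Y_{N+1}=D\cup\bigcup_e\sigma_e(Y_N).
\]
These are Lipschitz domains. The sets $D$ and $\sigma_e(Y_N)$ overlap exactly in $\sigma_e(\Pi^+\cup\Pi^-)$, and $Y_{N+1}\cap\sigma_e(B_2)=\sigma_e(Y_N)$.

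\textit{Proof of} (i). For a word $\gamma=e_1\cdots e_j$ of length $|\gamma|=j\leq N$, put
\[
\sigma_\gamma=\sigma_{e_1}\circ\dots\circ\sigma_{e_j},\qquad u_\gamma=\rho^{-jk}u\circ\sigma_\gamma\in\Wkp(Y_{N-j}).
\]
Let $D^j=D$ for $j<N$ and $D^N=Y_0$. Define $a_j,b_j,c_j\geq0$ by
\begin{gather*}
a_j^p=\sum_{|\gamma|=j}\rho^{nj}|Ju_\gamma|^p,\qquad
b_j^p=\sum_{|\gamma|=j}\rho^{nj}\dist(Ju_\gamma,V_0)^p,\\
c_j^p=\sum_{|\gamma|=j}\rho^{nj}\|\nabla^ku_\gamma\|^p_{L^p(D^j)}
=\sum_{|\gamma|=j}\|\nabla^ku\|^p_{L^p(\sigma_\gamma(D^j))}.
\end{gather*}
No point lies in more than two of the sets $\sigma_\gamma(D^{|\gamma|})$, so $\sum_jc_j^p\leq2\|\nabla^ku\|_{L^p(Y_N)}^p$.

For $|\gamma|<N$ consider the state $P_v=\pi_{D_v}u_\gamma$. By \eqref{poincare},
\begin{equation}\label{compare}
|J-Ju_\gamma|+\max_e|J_e-Ju_{\gamma e}|\lesssim\|\nabla^ku_\gamma\|_{L^p(D)}.
\end{equation}
By \eqref{near-motion} and Lemma~\ref{lem-cell}(a),
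\begin{equation}\label{soft}
\max_e|J_e|\leq\tfrac12|J|+C\sum_e\dist(J_e,V_0).
\end{equation}
Since the sockets are disjoint, $\sum_e\rho^n\leq1$. Thus the $\ell^p$ norm over the edges with weight $\rho^n$ lies between the weighted $\ell^1$ norm and the maximum. Combining Lemma~\ref{lem-cell}(b) and \eqref{soft} with \eqref{compare}, and applying Minkowski's inequality in $\gamma$, we obtain for $j<N$
\[
b_j\leq\tfrac12b_{j+1}+Cc_j,\qquad a_{j+1}\leq\tfrac12a_j+C(b_{j+1}+c_j).
\]
Also $b_N\lesssim c_N$, by \eqref{poincare} on $Y_0$. Taking $\ell^p$ norms in $j$ and absorbing the terms with the factor $1/2$, we get
\begin{equation}\label{sums}
\sum_jb_j^p\lesssim\|\nabla^ku\|_{L^p(Y_N)}^p,\qquad
\sum_ja_j^p\lesssim|Ju|^p+\|\nabla^ku\|_{L^p(Y_N)}^p.
\end{equation}
The bound on $b_0$ is (i).

\textit{Proof of} (ii). For $|\gamma|<N$, the connectedness of the graph, \eqref{poincare} and \eqref{compare} give
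\[
\|u_\gamma-P_{v^-}\|_{\Wkp(D)}\lesssim\|\nabla^ku_\gamma\|_{L^p(D)}+\sum_e|Ju_{\gamma e}|.
\]
Extend $u_\gamma-P_{v^-}$ from $D$ by Theorem~\ref{thm-stein}, add $P_{v^-}$, and undo the scaling. For $|\gamma|=N$ do the same with $Y_0$ and $\pi_{Y_0}u_\gamma$. We obtain functions $U_\gamma\in\Wkp(\sigma_\gamma(B_2))$ which agree with $u$ on $\sigma_\gamma(D^{|\gamma|})$ and satisfy
\begin{equation}\label{pieces}
\sum_\gamma\|\nabla^kU_\gamma\|^p_{L^p(\sigma_\gamma(B_2))}\lesssim\sum_j(a_j^p+c_j^p).
\end{equation}

Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$, and put $\chi_\gamma=\chi\circ\sigma_\gamma^{-1}$. Writing $\gamma'$ for $\gamma$ without its last letter, define
\[
U=U_\varnothing+\sum_{\gamma\neq\varnothing}\chi_\gamma(U_\gamma-U_{\gamma'}).
\]
Consider the set of points $x$ for which $\gamma$ is the longest word with $x\in\sigma_\gamma(B_2)$. On this set $U=U_{\gamma'}+\chi_\gamma(U_\gamma-U_{\gamma'})$, or $U=U_\varnothing$ if $\gamma$ is empty. If such a point lies in $Y_N$, then $U_\gamma(x)=u(x)$. If in addition $\gamma\neq\varnothing$ and $\chi_\gamma(x)\neq1$, then $x\in\sigma_\gamma(\Pi^+\cup\Pi^-)$, where $U_{\gamma'}=u$ as well. Hence $U$ extends $u$.

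Since $U_\gamma-U_{\gamma'}$ vanishes on $\sigma_\gamma(\Pi^+)$, the rescaled inequality \eqref{poincare} gives
\begin{equation}\label{cutoff}
\|\nabla^k(\chi_\gamma(U_\gamma-U_{\gamma'}))\|_{L^p(\sigma_\gamma(B_2))}\lesssim\|\nabla^k(U_\gamma-U_{\gamma'})\|_{L^p(\sigma_\gamma(B_2))}.
\end{equation}
The sets just considered partition $B_2$. Summing over them and using \eqref{pieces} and \eqref{sums} proves (ii).

\textit{Proof of} (iii). Let $\psi$ be a smooth function on $\Rn$ equal to $0$ on $\Pi^-$ and to $1$ on $\Pi^+$, and put $w_0=\psi x_n^{k-1}$. Take the motion with $P_{v^-}=0$ and $P_{v^+}=x_n^{k-1}$. By Lemma~\ref{lem-cell}(a), $J_e=t_ex_n^{k-1}$ with $|t_e|\leq1/2$. Define
\[
w_{N+1}=P_v\ \text{ on } D_v,\qquad
w_{N+1}=P_{e^-}+t_e\rho^k\,w_N\circ\sigma_e^{-1}\ \text{ on }\sigma_e(Y_N).
\]
The definitions agree on the overlaps, and $\|\nabla^kw_{N+1}\|_\infty\leq\frac12\|\nabla^kw_N\|_\infty$. \qed

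\section{The domain associated with an operator}\label{sec-domain}
Fix $L$ as in \eqref{def-L}. We may assume $|A|\leq1$. For each integer $m\geq1$ we discretize the operator $A(x/m)\nabla^k$ on the lattice $\Zn$ and realize the result by a linkage. In Sections~\ref{sec-domain}--\ref{sec-suff} all constants are independent of $m$, which we often omit from the notation.

\subsection{Discretization}
For $z\in\Zn$ put $Q_z=z+[0,1]^n$ and $|P|_z=|P(\cdot+z)|$. Fix $\theta\in C_c^\infty(\Rn)$ with $\sum_{y\in\Zn}\theta(\cdot-y)=1$. For a family $\bP=(P_z)_{z\in\Zn}$ in $\cP$, let
\[
I\bP=\sum_{y\in\Zn}\theta(\cdot-y)\,g_y,
\]
where $g_y$ is the polynomial of degree at most $k$ in each variable which takes the value $P_z(z)$ at each $z\in y+\{0,\dots,k\}^n$. If $P_z(z)=g(z)$ for a polynomial $g$ of degree at most $k$, then $I\bP=g$. There is a finite set $X\subset\Zn$, containing $0,\be_1,\dots,\be_n$, such that near $Q_z$ the function $I\bP$ depends only on the $P_{z+\nu}$ with $\nu\in X$. Put
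\[
\Delta_z=\max_{\nu\in X}|P_{z+\nu}-P_z|_z.
\]

Let $A_z$ be the mean of $A(\cdot/m)$ on $Q_z$, and let $t_z\leq2$ be the mean of $|A(\cdot/m)-A_z|$ on $Q_z$. Put $\omega_z=1/\log(3/t_z)$, with $\omega_z=0$ if $t_z=0$. The point of this choice is that for every finite $p$,
\begin{equation}\label{omega}
\|A(\cdot/m)-A_z\|_{L^p(Q_z)}\leq2t_z^{1/p}\leq C_p\,\omega_z.
\end{equation}
Define
\begin{equation}\label{def-N}
\begin{split}
\cN_z={}&\|A_z\nabla^kI\bP\|_{L^\infty(Q_z)}+\omega_z\|\nabla^kI\bP\|_{L^\infty(Q_z)}\\
&+\max_{|\alpha|\leq k-1}|\partial^\alpha(I\bP-P_z)(z)|.
\end{split}
\end{equation}
This is a seminorm in the tuple $\bP^z=(P_{z+\nu}(\cdot+z))_{\nu\in X}$, and $\cN_z\lesssim\Delta_z$. By John's ellipsoid theorem, any seminorm on $\cP^X$ is comparable to a Euclidean one, with constants depending only on the dimension. Hence there are uniformly bounded linear maps $T_z:\cP^X\to\cP^X$, vanishing on constant tuples, such that
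\begin{equation}\label{def-T}
|T_z\bP^z|\approx\cN_z.
\end{equation}
None of these objects depends on $p$.

\subsection{A periodic linkage}
Let $\cH$ consist of the hyperplanes not parallel to a coordinate hyperplane, and let $\eta\geq0$ be small. Index the inputs of $\cL(\eta T_z)$ by $X$, with $0$ first. Take the points of $\Zn$ as vertices. For each $z$ attach the translate by $z$ of $\cL(\eta T_z)$, identifying its input $\nu$ with the vertex $z+\nu$. Join each of its outputs to $z$ by an unlabelled edge, called a {\em spring}.

The resulting graph is connected, $\Zn$-periodic, and independent of $L$, $m$ and $\eta$. Draw it periodically in $\Rn$ in general position. If $n=2$, uncross it periodically as in Section~\ref{sec-cross}; the last piece of a spring remains a spring.

Assign lattice points $z(v)$ and $z(e)$ to the vertices and edges, compatibly with integer translations, with $z(z)=z$. We measure $P_v$ in the norm $|\cdot|_{z(v)}$, and the jump and defect at $e$ in the norm $|\cdot|_{z(e)}$. For a spring we put $\delta_e=|P_e|_{z(e)}$. Below, $\|\cdot\|_{\ell^p}$ is taken over lattice points, vertices or edges, as the index indicates.

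\begin{lem}\label{lem-lattice}
Let $\eta>0$ be small enough. Every finitely supported family $\bP=(P_z)$ extends to a unique state $(\tilde P_v)$ with zero defect at all hinges. This state vanishes beyond a fixed distance from the support of $\bP$, and
\begin{equation}\label{lat1}
\sum_{\text{\rm springs }e}|\tilde P_e|_{z(e)}^p\approx\sum_z\cN_z^p,\qquad
\|\tilde P_v-P_{z(v)}\|_{\ell^p}+\|\tilde P_e\|_{\ell^p}\lesssim\|\Delta_z\|_{\ell^p}.
\end{equation}
Every finitely supported state $(P_v)$ which extends $\bP$ satisfies
\begin{equation}\label{lat2}
\|P_v-\tilde P_v\|_{\ell^p}+\|\cN_z\|_{\ell^p}\lesssim\|\delta_e\|_{\ell^p}.
\end{equation}
The constants may depend on $\eta$.
\end{lem}

\begin{proof}
By uniqueness in Lemma~\ref{lem-compute}, $\sum\delta_e$ is a norm on the states of $\cL(0)$ which vanish at the inputs. By continuity, the corresponding norms for $\cL(T)$ are uniformly equivalent to it for $T$ near $0$. Hence any state of $\cL(T)$ differs from the motion with the same inputs by at most $C\sum\delta_e$. Apply this to the state which equals $P_1$ away from the inputs. It shows that the motion differs from $P_1$ by at most $C\max_c|P_c-P_1|$.

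Before uncrossing, these two facts give the second estimate in \eqref{lat1} and the bound on $P_v-\tilde P_v$ in \eqref{lat2}. The jumps of $(\tilde P_v)$ across the springs added for $z$ are, up to sign and translation, the components of $\eta T_z\bP^z$. So the first estimate in \eqref{lat1} follows from \eqref{def-T}. Each edge is crossed a bounded number of times, so by Section~\ref{sec-cross} these estimates survive uncrossing. Finally, for a spring $|\tilde P_e|\leq\delta_e+|P_e-\tilde P_e|$, which gives the bound on $\cN_z$ in \eqref{lat2}.
\end{proof}

\subsection{Definition of $\Omega_0$ and $\Phi$}
For $\eta=0$ the hyperplanes are periodic; denote them by $H_e^0$. Choose periodic sockets $\sigma_e^0$ for them, with each ball $\sigma_e^0(\overline{B_3})$ in the interior of some cube $Q_z$. For springs there is no hyperplane condition. The construction of Section~\ref{sec-frames}, carried out on the torus $\Rn/\Zn$, gives a periodic frame $(D_v^0)$. Here each edge is moved along the projection of a path leading to its own ball in $\Rn$. We arrange that the drawing meets the boundaries of the cubes $Q_z$ only by crossing faces perpendicularly at interior points, and that the bodies are straight cylinders near these crossings. Put
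\[
\Gamma_m^0=\bigcup_vD_v^0\ \cup\bigcup_{\text{hinges }e}\sigma_e^0(Y_m)\ \cup\bigcup_{\text{springs }e}\sigma_e^0(Y_0).
\]
This is an unbounded domain which does not depend on $L$.

For $\eta>0$ choose rigid motions $g_e$ with $g_e(H_e^0)=H_e$, taking the identity for springs. By Lemma~\ref{lem-compute} we can do this so that $g_e$ tends to the identity on $\sigma_e^0(B_3)$ as $\eta\to0$, uniformly in $e$ and $m$. Fix $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$, and put
\[
\Phi_m(x)=x+\sum_e\zeta\big((\sigma_e^0)^{-1}(x)\big)\,(g_e(x)-x).
\]
The Lipschitz constant of $\Phi_m-\mathrm{id}$ tends to $0$ with $\eta$, uniformly in $m$. For small $\eta$, the map $\Phi_m$ is therefore a diffeomorphism which preserves each $Q_z$ and is the identity near $\partial Q_z$. Put
\[
\sigma_e=g_e\circ\sigma_e^0,\qquad D_v=\Phi_m(D_v^0),\qquad \Gamma_m=\Phi_m(\Gamma_m^0).
\]
Then $\Gamma_m$ is the union of the bodies $D_v$, the hinges $\sigma_e(Y_m)$ and the springs $\sigma_e(Y_0)$. The bodies meet $\sigma_e(B_2)$ exactly in $\sigma_e(\Pi^\pm)\subset D_{e^\pm}$, and $\sigma_e(H_0)=H_e$ for each hinge.

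Let $\cQ_m=[-m^2,m^2]^n$ and
\[
K_m^0=\cQ_m\setminus\Gamma_m^0,\qquad K_m=\cQ_m\setminus\Gamma_m,\qquad
G_m=(\Rn\setminus\cQ_m)\cup\bigcup_vD_v.
\]
For $\eta=0$, periodicity and the shape of the bodies near the faces show that the sets $G_m$ are Lipschitz with constants independent of $m$. This persists for small $\eta$, since $\Phi_m-\mathrm{id}$ has small Lipschitz constant.

Choose closed cubes $q_m$ whose concentric doubles $2q_m$ are disjoint subsets of $B_1$ converging to a point of $\partial B_1$. Let $\tau_m$ be a similarity mapping $\cQ_m$ onto $q_m$. Define
\[
\Omega_0=B_1\setminus\bigcup_m\tau_m(K_m^0),\qquad \Omega=B_1\setminus\bigcup_m\tau_m(K_m).
\]
These sets are open. They are connected because $\Gamma_m^0$ and $\Gamma_m$ are connected and unbounded. Their boundaries are locally Lipschitz away from the limit point of the cubes. We have $\Omega=\Phi(\Omega_0)$, where $\Phi=\tau_m\circ\Phi_m\circ\tau_m^{-1}$ on $q_m$ and $\Phi$ is the identity elsewhere. We now fix $\eta>0$ so small that all of the above holds and $\Phi$ is $(1+\min(\epsilon,1))$-bi-Lipschitz. This choice does not depend on $p$.

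\section{The extension property implies the a priori estimate}\label{sec-nec}
We first prove the necessity of \eqref{CZ} in Theorem~\ref{thm-main}. No extension operator is assumed to exist.

\begin{theorem}\label{thm-nec}
Let $1\leq p<\infty$. If $\Omega$ is a $\Wkp$-extension domain, then $L$ satisfies \eqref{CZ}.
\end{theorem}

\subsection{A discrete estimate}
\begin{lem}\label{lem-discrete}
Under the hypothesis of Theorem~\ref{thm-nec}, for all large $m$ and all $\bP$ supported in $\frac12\cQ_m$,
\[
\|\Delta_z\|_{\ell^p}\lesssim\|\cN_z\|_{\ell^p}.
\]
\end{lem}

\begin{proof}
By the open mapping theorem, each $u\in\Wkp(\Omega)$ has an extension $U$ with $\|U\|_{\Wkp(\Rn)}\lesssim\|u\|_{\Wkp(\Omega)}$. If $u$ vanishes outside $q_m$, then $U=0$ on $2q_m\setminus q_m$. Hence
\[
\|u\|_{W^{k-1,p}(\Omega)}\leq\|U\|_{W^{k-1,p}(q_m)}\lesssim\operatorname{diam}(q_m)\,\|\nabla^kU\|_{L^p(q_m)}.
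\]
For large $m$ this term can be absorbed. Replacing $U$ by $0$ outside $q_m$ and rescaling, we see that every $u\in\Wkp(\Rn\setminus K_m)$ which vanishes outside $\cQ_m$ has an extension $U\in\Wkp(\Rn)$ with
\begin{equation}\label{block}
\|\nabla^kU\|_{L^p(\Rn)}\lesssim\|\nabla^ku\|_{L^p(\Rn\setminus K_m)}.
\end{equation}

Given $\bP$, take the state $(\tilde P_v)$ of Lemma~\ref{lem-lattice}. For each hinge write $\tilde P_e\circ\sigma_e=t_ex_n^{k-1}$. With $w_m$ and $\psi$ as in the proof of Proposition~\ref{prop-hinge}(iii), define
\[
u=\begin{cases}
\tilde P_v&\text{on a body } D_v,\\
\tilde P_{e^-}+t_e\,w_m\circ\sigma_e^{-1}&\text{on a hinge }\sigma_e(Y_m),\\
\tilde P_{e^-}+\tilde P_e\,(\psi\circ\sigma_e^{-1})&\text{on a spring }\sigma_e(Y_0).
\end{cases}
\]
For large $m$ this function is supported in the interior of $\cQ_m$, and we set it equal to $0$ outside $\cQ_m$. By \eqref{lat1},
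\[
\|\nabla^ku\|_{L^p(\Rn\setminus K_m)}\lesssim\|\cN_z\|_{\ell^p}+2^{-m}\|\Delta_z\|_{\ell^p}.
\]
The extension $U$ equals $P_z$ on $D_z$. Apply \eqref{poincare} in a ball $B(z,R)$ of fixed radius which contains the bodies $D_{z+\nu}$, $\nu\in X$. This gives $\Delta_z\lesssim\|\nabla^kU\|_{L^p(B(z,R))}$, and so $\|\Delta_z\|_{\ell^p}\lesssim\|\nabla^kU\|_{L^p(\Rn)}$. Combining these bounds with \eqref{block} and absorbing the term with $2^{-m}$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-nec}}
Let $f\in C_c^\infty(\Rn)$ and $f_m(x)=m^kf(x/m)$. Let $P_z$ be the Taylor polynomial of $f_m$ at $z$ of degree $k-1$. We write $C_f$ for constants which may depend on $f$. The quantities $P_z$, $\Delta_z$ and $\cN_z$ vanish for $|z|>C_fm$, so Lemma~\ref{lem-discrete} applies when $m$ is large.

We have $|\nabla^{k+1}f_m|\leq C_f/m$. Comparing the terms of top degree in $P_{z+\be_i}$ and $P_z$, we get $|\nabla^kf(z/m)|\leq C\Delta_z+C_f/m$. Therefore
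\[
\|\nabla^kf\|_{L^p(\Rn)}^p\lesssim\liminf_{m\to\infty}m^{-n}\sum_z\Delta_z^p.
\]
Since $I$ reproduces polynomials of degree $k$, the derivatives of $I\bP-f_m$ of order at most $k$ are bounded by $C_f/m$. Hence, whenever $my\in Q_z$,
\[
\cN_z\leq|A_z\nabla^kf(y)|+C_f(\omega_z+1/m).
\]
If $y$ is a Lebesgue point of $A$, then $A_z\to A(y)$ and $\omega_z\to0$ as $m\to\infty$. By dominated convergence,
\[
\limsup_{m\to\infty}m^{-n}\sum_z\cN_z^p\leq\|Lf\|_{L^p(\Rn)}^p.
\]
Lemma~\ref{lem-discrete} now gives \eqref{CZ}, with a constant independent of $f$. \qed

\section{Extension of Sobolev functions under the a priori estimate}\label{sec-suff}
The following theorem completes the proof of Theorem~\ref{thm-main}.

\begin{theorem}\label{thm-suff}
Let $1\leq p<\infty$. If $L$ satisfies \eqref{CZ}, then there is a bounded linear extension operator $\Wkp(\Omega)\to\Wkp(\Rn)$.
\end{theorem}

\subsection{Extension across one block}
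\begin{lem}\label{lem-block}
Assume \eqref{CZ}. For every $m$, each $u\in\Wkp(\Rn\setminus K_m)$ which vanishes outside $\cQ_m$ has an extension $U\in\Wkp(\Rn)$ which depends linearly on $u$ and satisfies \eqref{block}.
\end{lem}

\begin{proof}
Write $E=\|\nabla^ku\|_{L^p(\Rn\setminus K_m)}$ and consider the finitely supported state $P_v=\pi_{D_v}u$. Its defect at $e$ is at most a constant times the $L^p$ norm of $\nabla^ku$ on the two bodies $D_{e^\pm}$ and on the hinge or spring between them. This follows from \eqref{poincare} on the bodies, together with Proposition~\ref{prop-hinge}(i) for a hinge or \eqref{poincare} on $Y_0$ for a spring. Thus $\|\delta_e\|_{\ell^p}\lesssim E$, and by \eqref{lat2}
\begin{equation}\label{suff1}
\|P_v-\tilde P_v\|_{\ell^p}+\|\cN_z\|_{\ell^p}\lesssim E.
\end{equation}

Let $s=I\bP\in C_c^\infty(\Rn)$. By \eqref{omega} and \eqref{def-N}, $\|A(\cdot/m)\nabla^ks\|_{L^p(Q_z)}\lesssim\cN_z$. After a dilation, \eqref{CZ} applies with the same constant to the coefficients $A(\cdot/m)$, and it gives
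\[
\|\nabla^ks\|_{L^p(\Rn)}\lesssim E.
\]

Fix a large $R$ and put $h_z=\|s-P_z\|_{W^{k,\infty}(B(z,R))}$. By Taylor's formula and the last term in \eqref{def-N},
\[
h_z\lesssim\cN_z+\|\nabla^ks\|_{L^\infty(B(z,R))}.
\]
On each cube $Q_y$ the function $s$ belongs, after translation, to a fixed finite-dimensional space. So the $L^\infty$ and $L^p$ norms of $\nabla^ks$ on $Q_y$ are comparable, and $\|h_z\|_{\ell^p}\lesssim E$. Since $\Delta_z\lesssim\sum_{\nu\in X}h_{z+\nu}$, estimates \eqref{lat1} and \eqref{suff1} yield $\|P_v-P_{z(v)}\|_{\ell^p}\lesssim E$.

On $D_v$ we write
\[
u-s=(u-P_v)+(P_v-P_{z(v)})+(P_{z(v)}-s).
\]
Outside $\cQ_m$ we have $u=0$. If $R$ is large enough, each point there lies in a ball $B(z,R)$ for which $D_z\cap\cQ_m=\varnothing$, and hence $P_z=0$. Altogether,
\[
\|u-s\|_{\Wkp(G_m)}\lesssim E.
\]
Extend $u-s$ from $G_m$ by Theorem~\ref{thm-stein} and add $s$. We obtain $F\in\Wkp(\Rn)$ with $F=u$ on $G_m$ and $\|\nabla^kF\|_{L^p(\Rn)}\lesssim E$.

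It remains to correct $F$ in the balls $\sigma_e(B_2)$ which lie in $\cQ_m$. Since $F=u$ on $\sigma_e(\Pi^\pm)$, inequality \eqref{poincare} gives $|J(u\circ\sigma_e)|\lesssim\|\nabla^kF\|_{L^p(\sigma_e(B_2))}$. By Proposition~\ref{prop-hinge}(ii), the restriction of $u$ to $\Gamma_m\cap\sigma_e(B_2)$ has an extension $U_e$ to $\sigma_e(B_2)$, and
\[
\sum_e\|\nabla^kU_e\|^p_{L^p(\sigma_e(B_2))}\lesssim E^p.
\]
The function $U=F+\sum_e(\chi\circ\sigma_e^{-1})(U_e-F)$ extends $u$. It satisfies \eqref{block} by the argument used for \eqref{cutoff}. Each step is linear in $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-suff}}
Let $u\in\Wkp(\Omega)$. The interiors of the shells $2q_m\setminus q_m$ are similar to one connected Lipschitz domain. By \eqref{poincare} and Theorem~\ref{thm-stein}, the restriction of $u$ to such a shell extends linearly to a function $F_m$ on $2q_m$ with
\[
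\|\nabla^kF_m\|_{L^p(2q_m)}\lesssim\|\nabla^ku\|_{L^p(2q_m\setminus q_m)}.
\]
The function $u-F_m$ vanishes on the shell. Apply Lemma~\ref{lem-block} to it, after rescaling, and add $F_m$. Doing this for every $m$, we extend $u$ to a function $U\in\Wkp_{\rm loc}(B_1)$ with
\[
\|\nabla^kU\|_{L^p(B_1)}\lesssim\|\nabla^ku\|_{L^p(\Omega)}.
\]
Apply \eqref{poincare} on the balls $B_r$, $r\uparrow1$, with $G'$ a fixed small ball in $\Omega$. This gives $\|U\|_{\Wkp(B_1)}\lesssim\|u\|_{\Wkp(\Omega)}$. Finally, extend $U$ from $B_1$ by Theorem~\ref{thm-stein}. \qed

\section{Prescribing the set of exponents}\label{sec-exp}
By Theorem~\ref{thm-main}, Corollary~\ref{cor-exp} will follow once we find an operator for which \eqref{CZ} fails, in the range $1<p<\infty$, exactly when $p\in\cZ$. We use a phenomenon familiar from Kondrat'ev's theory \cite{kondratiev}: a homogeneous solution obstructs the estimate at one critical exponent. We also need the following inequality.

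\begin{known}[Ne\v{c}as \cite{necas}]\label{thm-necas}
If $G$ is a bounded Lipschitz domain and $1<p<\infty$, then
\[
\inf_{c\in\R}\|\lambda-c\|_{L^p(G)}\lesssim\|\nabla\lambda\|_{W^{-1,p}(G)}\qquad\text{for all }\lambda\in L^p(G).
\]
\end{known}

\subsection{Operators with one exceptional exponent}
For $\beta\in\R$ and $x\neq0$ put
\[
W_\beta(x)=\nabla^k|x|^\beta\Big/\prod_{0\leq2j<k}(\beta-2j).
\]
The numerator vanishes exactly when $|x|^\beta\in\cP$, that is, at the zeros of the denominator. At these values its derivative in $\beta$ is $\nabla^k(|x|^\beta\log|x|)\neq0$. Thus $W_\beta(x)$ is smooth in $(\beta,x)$ and never zero. It is homogeneous of degree $\beta-k$ and equivariant under orthogonal maps, and $\nabla W_\beta$ is a symmetric tensor.

For $1<q<\infty$, let $L_qf(x)$ be the component of $\nabla^kf(x)$ orthogonal to $W_{k-n/q}(x)$. This is an operator of the form \eqref{def-L}, and its coefficients depend continuously on $q$ in the uniform norm.

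\begin{lem}\label{lem-exp}
Let $\cZ$ be as in Corollary~\ref{cor-exp}. If $p\in(1,\infty)\setminus\cZ$, then the operators $L_q$, $q\in\cZ$, satisfy \eqref{CZ} with a common constant. For $p=q$, the operator $L_q$ does not satisfy \eqref{CZ}, even on $C_c^\infty(B_1)$.
\end{lem}

\begin{proof}
Write $W=W_\beta$, and let $S$ denote a string of $k-1$ indices. We claim that the linear map
\begin{equation}\label{symbol}
\xi\mapsto\big(\xi_iW_{jS}(x)-\xi_jW_{iS}(x)\big)_{i,j,S}
\end{equation}
is injective on $\Rn$ for each $x\neq0$, unless $n=2$ and $\beta=k-1$. We may take $x=\be_1$. If $\xi\neq0$ lies in the kernel, then $W(\be_1)$ is a nonzero multiple of $\xi^{\otimes k}$. The line $\R\xi$ is then invariant under the orthogonal maps fixing $\be_1$. Hence, for some $c\neq0$, either $W=c|x|^{\beta-2k}x^{\otimes k}$, or $n=2$ and $W=c|x|^{\beta-2k}(-x_2,x_1)^{\otimes k}$. In the first case the identity $\partial_2W_{121\cdots1}=\partial_1W_{221\cdots1}$ at $\be_1$ gives $c=0$, a contradiction. In the second, the identity $\partial_2W_{12\cdots2}=\partial_1W_{22\cdots2}$ gives $\beta-k=-1$. This proves the claim.

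The numbers $\beta=k-n/q$ with $q\in\cZ$ lie in a compact set which avoids the excluded case. The constants below are therefore uniform in $q$.

Let $f\in C_c^\infty(\Rn)$ and write $\nabla^kf=\lambda W+g$, where $g=L_qf$. The symmetry of $\nabla^{k+1}f$ and of $\nabla W$ gives
\[
\partial_i\lambda\,W_{jS}-\partial_j\lambda\,W_{iS}=\partial_jg_{iS}-\partial_ig_{jS}.
\]
As \eqref{symbol} is injective, $\nabla\lambda$ is a combination of first derivatives of $g$, with coefficients which are smooth away from the origin. Let $R_j=\{2^j<|x|<2^{j+2}\}$ for $j\in\mathbb{Z}$. By Theorem~\ref{thm-necas} and scaling, there are numbers $c_j$ with
\[
\|\nabla^kf-c_jW\|_{L^p(R_j)}\lesssim\|g\|_{L^p(R_j)}.
\]
We have $\|W\|_{L^p(R_j)}\approx\kappa^j$, where $\kappa=2^{n/p-n/q}$. Thus the sequence $y_j=c_j\kappa^j$ lies in $\ell^p$. Comparing on $R_j\cap R_{j+1}$, we get
\[
|y_{j+1}-\kappa y_j|\lesssim\|g\|_{L^p(R_j\cup R_{j+1})}.
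\]
It follows that $|1-\kappa|\,\|y_j\|_{\ell^p}\lesssim\|g\|_{L^p(\Rn)}$. Since $|1-\kappa|$ is bounded below for $q\in\cZ$, this proves the first assertion.

For the second, fix a nonzero $\phi\in C_c^\infty((-2,-1))$, let $t$ be large, and put $f(x)=|x|^\beta h(\log|x|)$. If $|x|^\beta\notin\cP$, take $h=\phi(\cdot/t)$. Otherwise take $h'=\phi(\cdot/t)$ and $h(0)=0$. In both cases $f\in C_c^\infty(B_1)$, and $\nabla^kf$ vanishes outside $\{e^{-2t}<|x|<e^{-t}\}$. On this annulus
\[
\nabla^kf=c\,\phi\big(t^{-1}\log|x|\big)W+O\big(t^{-1}|x|^{-n/q}\big),
\]
with $c\neq0$ independent of $t$. Hence $\|\nabla^kf\|_{L^q}^q\approx t$, while $\|L_qf\|_{L^q}^q\lesssim t^{1-q}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor-exp}}
If $\cZ$ is empty, take $L=\nabla^k$. Otherwise let $(r_i)$ be a dense sequence in $\cZ$, and put $x_i=10i\,\be_1$. Let $L$ be the translate of $L_{r_i}$ by $x_i$ on the ball $B(x_i,1)$, and let $L=\nabla^k$ elsewhere.

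Suppose $p\notin\cZ$. Given $f\in C_c^\infty(\Rn)$, put $f_i=f(\cdot+x_i)$. Apply Lemma~\ref{lem-exp} to $\chi(f_i-\pi_Gf_i)$, where $G=B_2\setminus\overline{B_1}$ and $\chi$ is the cutoff from Section~\ref{sec-hinges}. Using \eqref{poincare} on $G$, we get
\[
\|\nabla^kf\|_{L^p(B(x_i,1))}\lesssim\|Lf\|_{L^p(B(x_i,2))}
\]
uniformly in $i$. Summing $p$th powers gives \eqref{CZ}.

Suppose $p\in\cZ$. If $L$ satisfied \eqref{CZ}, then all the $L_{r_i}$ would satisfy it on $C_c^\infty(B_1)$ with a common constant. By continuity so would $L_p$, contrary to Lemma~\ref{lem-exp}. The domain which Theorem~\ref{thm-main} associates with $L$ therefore has the required property. \qed

\end{document}
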